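\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\bc}{\mathbf c}
\newcommand{\bb}{\mathbf b}
\newcommand{\bx}{\mathbf x}
\newcommand{\K}{\mathcal K}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sech}{sech}

\begin{document}
\title[Soliton resolution for the BBM equation]{A monotonicity formula for the Benjamin--Bona--Mahony equation with application to soliton resolution outside the sound cone}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every $H^1$ solution of the Benjamin--Bona--Mahony equation decomposes, as $t\to+\infty$, into an ordered train of solitary waves in $H^1(|x|>\sigma t)$, for every $\sigma>1$. No smallness, sign, decay or genericity assumption is made. The same holds for the equal width equation, for every $\sigma>0$. The main tool is an explicit cubic functional with an exponential weight, which decreases strictly along every nonzero solution other than the corresponding solitary wave.
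\end{abstract}
\maketitle

\section{Introduction}
\noindent The Benjamin--Bona--Mahony equation (BBM)
\begin{equation}\label{BBM}
u_t-u_{txx}+u_x+(u^2)_x=0,\qquad (t,x)\in\R^2,
\end{equation}
was proposed in \cite{Pe}, \cite{BBM} as a model for long water waves. It is the case $\kappa=1$ of the family
\begin{equation}\label{eq}
u_t-u_{txx}+\kappa u_x+(u^2)_x=0,\qquad \kappa\in\R .
\end{equation}
The case $\kappa=0$ is the equal width equation of Morrison, Meiss and Cary \cite{MMC}. Equation \eqref{eq} is invariant under $u\mapsto u(-t,-x)$, while $u\mapsto -u(t,-x)$ changes $\kappa$ into $-\kappa$. For $|c|>|\kappa|$ it has the solitary waves $\varphi_c(x-ct)$, where
$$
\varphi_c(x)=\tfrac32(c-\kappa)\sech^2(k_cx/2),\qquad k_c=\sqrt{1-\kappa/c}\in(0,\sqrt2).
$$
With $p=\frac12e^{-|x|}$, it takes the form
\begin{equation}\label{flux}
u_t+j_x=0,\qquad j=p*(\kappa u+u^2),
\end{equation}
and it conserves $E(u)=\int\rho(u)$ and $H(u)=\int h(u)$, where
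$$
\rho(u)=u^2+u_x^2,\qquad h(u)=\kappa u^2+\tfrac23u^3 .
$$

Numerical experiments have long suggested that general solutions of \eqref{BBM} break up into solitary waves followed by a slower remainder (see \cite{Bo2}). This is an instance of the soliton resolution conjecture \cite{Tao}. For the KdV and Benjamin--Ono equations the resolution is proved by means of complete integrability (\cite{ES}, \cite{GGM}). Non integrable examples include the radial energy critical wave equation (\cite{DKM}, \cite{JL}). The BBM equation is not integrable: it has only three local conservation laws \cite{Ol}, and inelastic collisions of its solitary waves are exhibited in \cite{MMM}, \cite{MM2}.

The known results on resolution for \eqref{BBM} are perturbative. For $c>1$, the orbital stability of $\varphi_c$ goes back to \cite{Be}, \cite{Bo1}. Miller and Weinstein \cite{MW} obtained asymptotic stability in weighted spaces. In $H^1$ it is due to Mizumachi \cite{Mi}, El Dika \cite{ED} and Martel \cite{Ma}, who follow the approach of Martel and Merle \cite{MM1} and rely on a rigidity theorem for localized solutions \emph{close to a solitary wave}. A recent virial approach for all powers is given in \cite{CDM}. El Dika and Martel \cite{EM} treated data close to a sum of decoupled waves with strictly ordered speeds. Kwak and Mu\~noz \cite{KM} proved that small solutions decay in exterior regions. We are not aware of any description of general large solutions.

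We first establish an exact monotonicity formula for \eqref{eq}. We then use it to prove the resolution outside the cone $|x|\le|\kappa|t$, for all $H^1$ data and without extracting a sequence of times. For $a>0$ we write $N_a(f)=\int e^{ax}\rho(f)\,dx$.

\begin{definition}\label{defZ}
Let $c>|\kappa|$, $k=k_c$ and $\beta=k^2$. For $f\in H^1(\R)$ with $N_k(f)<\infty$, put
$$
v(\xi)=\frac{f(\xi/k)}{3(c-\kappa)},\qquad w(\xi)=\int_\xi^{+\infty}v,
$$
and
$$
Z_c(f)=\int_\R e^{\xi}\Bigl(v^2+\frac\beta2v_\xi^2+\beta v^3-3\beta wv^2-\frac{1-\beta}3w^3\Bigr)d\xi .
$$
\end{definition}

\begin{theorem}\label{mono}
Let $c>|\kappa|$ and let $u$ be an $H^1$ solution of \eqref{eq} with $N_{k_c}(u(0))<\infty$. Then
$$
t\longmapsto e^{-ck_ct}Z_c(u(t))
$$
is non increasing on $\R$. It is strictly decreasing unless $u(0)$ is zero or a translate of $\varphi_c$.
\end{theorem}

Our main result is the following.

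\begin{theorem}\label{resolution}
Let $\kappa\in\R$ and let $u$ be the solution of \eqref{eq} with datum $u_0\in H^1(\R)$. There exist two sequences, each of them empty, finite or infinite,
$$
c_1^+\ge c_2^+\ge\dots>|\kappa|,\qquad c_1^-\le c_2^-\le\dots<-|\kappa|,
$$
which can accumulate only at $\pm|\kappa|$, and $C^1$ functions $x_i^\pm$, with the following properties as $t\to+\infty$. We have $\dot x_i^\pm(t)\to c_i^\pm$ and $\pm(x_i^\pm-x_{i+1}^\pm)(t)\to+\infty$, and for every $\sigma>|\kappa|$,
\begin{equation}\label{cv}
\Bigl\|u(t)-\sum_{\pm}\sum_{|c_i^\pm|\ge\sigma}\varphi_{c_i^\pm}(\cdot-x_i^\pm(t))\Bigr\|_{H^1(|x|>\sigma t)}\longrightarrow0 .
\end{equation}
\end{theorem}

We also remove the closeness assumption from the rigidity theorem mentioned above.

\begin{theorem}\label{rigidity}
Let $u\not\equiv0$ be an $H^1$ solution of \eqref{eq}. Assume that for some function $x(\cdot)$ with $\liminf_{|t|\to\infty}x(t)/t>|\kappa|$,
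$$
\lim_{R\to\infty}\ \sup_{t\in\R}\int_{|x-x(t)|>R}\rho(u(t))\,dx=0 .
$$
Then $u(t)=\varphi_c(\cdot-x_0-ct)$ for some $c>|\kappa|$ and $x_0\in\R$. In particular, \eqref{BBM} has no breather moving with speed larger than $1$.
\end{theorem}

\begin{remark}
The linear group velocities of \eqref{BBM} fill $[-\frac18,1]$. On the right, Theorem \ref{resolution} thus covers all supersonic speeds, hence all positive solitary waves. We make no claim inside the cone, including its part $-t\le x<-t/8$, which is treated for small data in \cite{KM}. We do not prove that the speeds $c_i^\pm$ are distinct.
\end{remark}

\begin{remark}
Passing to limit solutions by almost monotonicity is the method of \cite{MM1}, \cite{MMT}, adapted to \eqref{BBM} in \cite{Mi}, \cite{ED}, \cite{EM}. One-sided exponential weights go back to Kato \cite{Ka}. The idea of replacing linearization by a monotone quantity attached to the right edge of the solution is used by Molinet \cite{Mo} for peakon equations, where monotonicity comes from the sign of the momentum density. No such sign is available for \eqref{eq}.
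\end{remark}

Section \ref{s2} collects the weighted estimates we need, and Section \ref{s3} proves Theorem \ref{mono}. In Section \ref{s4} we show that a front moving faster than $|\kappa|$ produces a solitary wave. Theorems \ref{resolution} and \ref{rigidity} are proved in Section \ref{s5}. The appendix contains the proof of the almost monotonicity lemma.

\section{Well-posedness and almost monotonicity results}\label{s2}
Let $B_M$ be the closed ball of radius $M$ in $H^1(\R)$. We set
$$
\Psi_a(x)=\frac1{1+e^{-ax}},\qquad \|f\|_y^2=\int_\R\Psi_1(x-y)\rho(f)\,dx .
$$
Note that $0<\Psi_a'\le a\min(\Psi_a,e^{-a|x|})$ and $|\Psi_a''|\le a\Psi_a'$. For a sequence bounded in $H^1$, the condition $\|f_n\|_{y_n}\to0$ means that $\|f_n\|_{H^1(y_n-A,+\infty)}\to0$ for every $A$. It is also equivalent to $\int\Psi_a(x-y_n)\rho(f_n)\to0$, for any fixed $a>0$.

Let $\omega>0$ satisfy $|\omega'|\le a\omega$ with $a<2$, and let $|\cdot|_\omega$ be the norm of $L^2(\omega\,dx)$. For $g=p*f$ and $\mu_a=(1-a^2/4)^{-1}$ we have
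\begin{equation}\label{weight}
\int\omega fg\ge0,\qquad |g|_\omega\le\mu_a|f|_\omega,\qquad |g_x|_\omega\le C_a|f|_\omega .
\end{equation}
Indeed, $\omega(x)\le e^{a|x-y|}\omega(y)$, so Young's inequality bounds $g$ and $g_x$ in $L^2(\omega\,dx)$. Then
$\int\omega fg=\int\omega(g^2+g_x^2)+\int\omega'gg_x\ge\mu_a^{-1}|g|_\omega^2$.

Since $g_{xx}=g-f$, the operator $\partial_xp\,*$ maps $L^2(\omega\,dx)$ into $H^1(\omega\,dx)$. Thus \eqref{flux} is an ordinary differential equation in $H^s\cap H^s(\omega\,dx)$ for each integer $s\ge1$. By the conservation of $E$ and Gronwall's lemma its flow is global and continuous, and solutions with data in $B_M$ satisfy
\begin{equation}\label{lip}
\|u(t)-\tilde u(t)\|_y\le e^{C|t|}\|u(0)-\tilde u(0)\|_y,\qquad N_a(u(t))\le e^{C|t|}N_a(u(0)).
\end{equation}
Here $C$ is uniform in $y$, and in $a$ bounded away from $2$.

\begin{lemma}\label{propag}
Let $u_n$ be solutions bounded in $H^1$, let $U_1,\dots,U_m$ be $H^1$ solutions, possibly zero, and suppose $x_i^n-x_{i+1}^n\to+\infty$. If
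$\|u_n(t)-\sum_iU_i(t,\cdot-x_i^n)\|_{x_m^n}\to0$
for $t=0$, then this holds locally uniformly in $t\in\R$.
\end{lemma}
\begin{proof}
The products of two distinct terms of the sum tend to zero in $L^2$, locally uniformly in $t$. So the sum solves \eqref{flux} up to an error tending to zero in $H^1$, and the Gronwall argument giving \eqref{lip} applies.
\end{proof}

The function $E(\varphi_c)=\frac65c^2k_c^3(5+k_c^2)$ increases to $+\infty$ on $(|\kappa|,\infty)$, with positive derivative. Since $H'(\varphi_c)=cE'(\varphi_c)$, the action $S_b=E-H/b$ satisfies $\frac{d}{dc}S_b(\varphi_c)=(1-c/b)\frac d{dc}E(\varphi_c)$. Hence
\begin{equation}\label{action}
S_b(\varphi_c)<S_b(\varphi_b)\qquad\text{for } b,c>|\kappa|,\ c\ne b .
\end{equation}

Finally we set $a_c=\sqrt2\,k_c$. The next lemma is a variant of the almost monotonicity results of \cite{ED}, \cite{EM}, \cite{KM}. What matters for us is that it allows a rate $a>k_c$.

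\begin{lemma}\label{almost}
Let $M>0$ and $\sigma_0>|\kappa|$. There exist $\eta,\eps,a_0,C>0$ such that every solution with datum in $B_M$ and every $C^1$ function $z$ satisfy
\begin{equation}\label{am}
\frac d{dt}\int W(x-z)(\rho-\lambda h)(u)\,dx\le C(1+\lambda\dot z)\sup_{\{x\,:\,|u(t,x)|>\eps\}}W'(x-z)
\end{equation}
(with $\sup\emptyset=0$) in each of the following cases:
\begin{enumerate}
\item[(i)] $\lambda=0$, $\dot z\ge c-\eta$ and $0<a\le a_c$ for some $c\ge\sigma_0$, and either $W=\Psi_a$, or $W=e^{ax}$ and $N_a(u(0))<\infty$;
\item[(ii)] $0\le\lambda\le1/\sigma_0$, $\dot z\ge\sigma_0$ and $W=\Psi_{a_0}$.
\end{enumerate}
Moreover, $(\rho-\lambda h)(u)\ge0$ wherever $|u|\le\eps$, for $0\le\lambda\le1/\sigma_0$.
\end{lemma}

\section{A monotonicity formula for solutions decaying to the right}\label{s3}
\subsection{First properties of $Z_c$}
Translations do not affect the sign of $Z_c$, since
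\begin{equation}\label{trans}
Z_c(f(\cdot-y))=e^{k_cy}Z_c(f).
\end{equation}

\begin{lemma}\label{Zcont}
For $f\in B_M$ we have $|Z_c(f)|\le C(c,M)N_{k_c}(f)$. For any $a,B>0$, the map $(c,f)\mapsto Z_c(f)$ is continuous on $\{c>|\kappa|:k_c<a\}\times\{f\in B_M:N_a(f)\le B\}$, the second factor being equipped with $\|\cdot\|_0$.
\end{lemma}
\begin{proof}
If $f\in B_M$ and $N_a(f)\le B$ with $a\ge k=k_c$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{wbound}
|w(\xi)|\le Ce^{-a\xi/(2k)}\quad(\xi\ge0),\qquad |w(\xi)|\le C(1+|\xi|)^{1/2}\quad(\xi\le0).
\end{equation}
Taking $a=k$, we get $|Z_c(f)|\le C$ when $N_k(f)=1$. The first claim follows from \eqref{trans}. If $a>k$, the contribution of $|\xi|>A$ to $Z_c(f)$ tends to zero as $A\to\infty$, uniformly in $f$ and locally uniformly in $c$. On $[-A,A]$, the functions $v$ and $w$ depend continuously on $(c,f)$ in $H^1$.
\end{proof}

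\subsection{Proof of Theorem \ref{mono}}
As in \cite{MMM}, we rescale in the frame of the solitary wave:
$$
u(t,x)=3(c-\kappa)\,v(\tau,\xi),\qquad \xi=k(x-ct),\quad\tau=(c-\kappa)kt .
$$
Primes denote $\xi$-derivatives. With $w=\int_\xi^\infty v$, equation \eqref{eq} becomes
\begin{equation}\label{eqJ}
w_\tau=J,\qquad v_\tau=-J',\qquad J-\beta J''=\mathcal R:=v''-v+3v^2 .
\end{equation}
By \eqref{trans}, $Z(\tau):=e^{-ckt}Z_c(u(t))$ is the integral of Definition \ref{defZ} evaluated on $v(\tau)$. Put
$$
\zeta=v'+v-wv,\qquad P=e^{\xi/2}\zeta,\qquad F=e^{\xi/2}J .
$$
We claim that
\begin{equation}\label{identity}
\frac{dZ}{d\tau}=-\int_\R\Bigl[\frac13P^2+\frac32\Bigl(\beta F'+\frac43P\Bigr)^2+\frac{\beta(4-\beta)}8F^2\Bigr]d\xi .
\end{equation}
Since $\beta J=-v+(1-\beta\partial_\xi^2)^{-1}((1-\beta)v+3\beta v^2)$, estimates \eqref{weight} and \eqref{wbound} show that $Z$ and the right-hand side of \eqref{identity} are continuous on $H^1\cap H^1(e^\xi d\xi)$. By density we may assume that $v\in H^3\cap H^3(e^\xi d\xi)$, which justifies the integrations by parts below.

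Let $D=1+\partial_\xi$, so that $\int e^\xi Dg=0$ and $-\int e^\xi gJ'=\int e^\xi J\,Dg$. From \eqref{eqJ} we get $dZ/d\tau=\int e^\xi JG$, where
\begin{align*}
G&=D\bigl(2v-\beta Dv'+3\beta v^2-6\beta wv\bigr)-3\beta v^2-(1-\beta)w^2=\Gamma+\beta G_1,\\
\Gamma&=2v+2v'-w^2,\\
G_1&=-v'-2v''-v'''+6v^2+6vv'-6wv-6wv'+w^2 .
\end{align*}
Using $w'=-v$, we find
$$
D^2\Gamma=2v+6v'+6v''+2v'''-w^2+4wv-2v^2+2wv',
$$
and therefore
$$
G_1+D^2\Gamma=v'''+4v''+5v'+2v+6vv'+4v^2-2wv-4wv'=\mathcal R'+2\zeta+4\zeta' .
$$
Thus $G=(1-\beta D^2)\Gamma+\beta(\mathcal R'+2\zeta+4\zeta')$. Moving $1-\beta D^2$ onto $J$ and using \eqref{eqJ}, we obtain
\begin{equation}\label{three}
\frac{dZ}{d\tau}=\int e^\xi\,\Gamma\mathcal R+\beta\int e^\xi J(2\zeta+4\zeta')+\beta\int e^\xi J\mathcal R' .
\end{equation}

For the first integral we use the pointwise identity
$$
\Gamma\mathcal R+3\zeta^2=D\bigl[(v+v')^2+2v^3-4wv^2+w^2(v-v')\bigr],
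$$
both sides of which equal $(v+v')(v+3v'+2v''+6v^2-6wv)+w^2(v-v'')$. It gives $\int e^\xi\Gamma\mathcal R=-3\int P^2$. For the second one, $e^{\xi/2}(2\zeta+4\zeta')=4P'$, so it equals $-4\int F'P$. For the third one, $e^{\xi/2}\mathcal R'=(\partial_\xi-\frac12)F-\beta(\partial_\xi-\frac12)^3F$, so
$$
\int e^\xi J\mathcal R'=-\frac{4-\beta}8\int F^2-\frac{3\beta}2\int F'^2 .
$$
Since $3P^2+4\beta F'P+\frac32\beta^2F'^2=\frac13P^2+\frac32(\beta F'+\frac43P)^2$, \eqref{three} yields \eqref{identity}. As $0<\beta<2$, the function $Z$ is non increasing.

If $dZ/d\tau$ vanishes at some time, then $\zeta=(v-w+\frac12w^2)'$ vanishes identically at that time. Letting $\xi\to+\infty$, we get $w'=-w+\frac12w^2$. The only solutions defined on $\R$ and tending to $0$ at $+\infty$ are $w=0$ and $w=2/(1+e^{\xi-\xi_0})$. They give $u=0$ and the translates of $\varphi_c$. Uniqueness for the Cauchy problem completes the proof. \hfill$\square$

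\medskip
Applying the theorem with the parameter $c'$ to $\varphi_c(x-ct)$ and using \eqref{trans}, we note that
\begin{equation}\label{Zsol}
Z_{c'}(\varphi_c)<0\qquad\text{if } |\kappa|<c'<c \text{ and } k_{c'}<2k_c .
\end{equation}

\section{Emergence of solitary waves}\label{s4}
We fix $M$, $\sigma_0>|\kappa|$ and the constants $\eta,\eps,a_0$ of Lemma \ref{almost}. All solutions take their values in $B_M$ and all speeds are at least $\sigma_0$. In particular, $a_c$ stays in a compact subset of $(0,2)$.

\subsection{Modulation on a half-line}
For $\bc=(c_1,\dots,c_m)$, not necessarily ordered, write $\bc^i=(c_1,\dots,c_i)$ and $\varphi_{\bc,\bx}=\sum_l\varphi_{c_l}(\cdot-x_l)$. Define
\begin{equation}\label{dist}
d_\bc(f)=\inf_{x_1>\dots>x_m}\Bigl\{\|f-\varphi_{\bc,\bx}\|_{x_m}+\sum_{l<m}\frac1{x_l-x_{l+1}}\Bigr\}.
\end{equation}
This quantity is continuous in $(\bc,f)$. Its smallness says nothing about $f$ far to the left of $x_m$. For $m=0$ we put $d_\bc=0$, $\varphi_{\bc,\bx}=0$ and $x_m=+\infty$.

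\begin{lemma}\label{modul}
To each $f\in B_M$ with $d_\bc(f)$ small enough one can associate centers $x_1>\dots>x_m$, the centers relative to $\bc^i$ being $x_1,\dots,x_i$, in such a way that for every $\theta>0$ there is $\delta>0$ with the following properties.
\begin{enumerate}
\item[(i)] If $d_\bc(f)\le\delta$, the expression in braces in \eqref{dist} is at most $\theta$ at these centers. Along a solution with $d_\bc(u(t))\le\delta$, the centers are $C^1$ and $|\dot x_l-c_l|\le\theta$.
\item[(ii)] Suppose $d_\bc(f_n)\le\delta$ and $d_\bb(f_n)\to0$, where $\bb$ has length $q\le m$. Then $|b_l-c_l|\le\theta$ for $l\le q$, and for large $n$ the centers relative to $\bb$ are within distance $1$ of $x_1^n,\dots,x_q^n$. If $q<m$, then $x_q^n-x_{q+1}^n\to\infty$.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose first that the expressions in braces for $(f_n,\bc,\bx^n)$ and for $(f_n,\bb^n,\mathbf y^n)$ both tend to zero. Then $b_l^n\to c_l$ and $x_l^n-y_l^n\to0$ for all common indices. Indeed, the $b_l^n$ are bounded because $f_n\in B_M$. Assume the claim for the indices smaller than $l$, and subtract the first $l-1$ waves from $f_n$. In the norm $\|\cdot\|_0$, the remainder is close to $\varphi_{c_l}$ when centered at $x_l^n$, and to $\varphi_{b_l^n}$ when centered at $y_l^n$. The heights of these waves are bounded below, so $x_l^n-y_l^n$ is bounded, and the two profiles coincide in the limit.

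Now let $\bx'$ nearly minimize \eqref{dist}. On $[x_l'-1,x_l'+1]$, the function $y\mapsto\int f\varphi_{c_l}'(\cdot-y)$ is $C^1$-close to the one obtained for $f=\varphi_{c_l}(\cdot-x_l')$, whose only zero is $x_l'$ and is simple. Define $x_l$ as its unique zero in this interval. By the first paragraph, $x_l$ does not depend on $\bx'$. Along a solution, the implicit function theorem and \eqref{flux} give
$$
\dot x_l=\int j\,\varphi_{c_l}''(\cdot-x_l)\Big/\int u\,\varphi_{c_l}''(\cdot-x_l).
$$
Since $j=c\varphi_c$ when $u=\varphi_c$, this proves (i).

The first two assertions of (ii) follow from the first paragraph by contradiction. For the last one, note that $f_n(x^n_{q+1})\ge\frac12\varphi_{c_{q+1}}(0)$. If $x^n_q-x^n_{q+1}$ were bounded along a subsequence, we would have $f_n(x_{q+1}^n)\le\varphi_{b_q}(x^n_q-x^n_{q+1}-1)+o(1)$. This is impossible for small $\delta$, by (i).
\end{proof}

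\subsection{A compactness result}
\begin{definition}\label{deffast}
A solution $U$ is \emph{$\gamma$-fast} if, for all $t\le0$,
$$
|U(t,x)|\le\eps/2\ \text{ for } x\ge\gamma t,\qquad\text{and}\qquad N_{a_\gamma}(U(t))\le C_*e^{a_\gamma\gamma t}.
$$
Here $C_*=C_*(M,\sigma_0)$ is the constant in \eqref{tail} below.
\end{definition}
Every $\gamma$-fast solution satisfies
\begin{equation}\label{Zfast}
Z_\gamma(U(0))\le0 .
\end{equation}
Indeed, for $c<\gamma$ close to $\gamma$ we have $k_c<a_\gamma$, and H\"older's inequality gives $N_{k_c}(U(t))\le Ce^{k_c\gamma t}$. By Lemma \ref{Zcont}, $e^{-ck_ct}Z_c(U(t))\to0$ as $t\to-\infty$. Theorem \ref{mono} then gives $Z_c(U(0))\le0$, and we let $c\to\gamma$.

\begin{lemma}\label{compact}
Let $\bc$ have length $m\ge0$. Let $u_n$ be solutions such that $d_\bc(u_n(t))\to0$ uniformly on $[s_n,\tau_n]$, where $\tau_n-s_n\to\infty$, and put $r_n(t)=u_n(t)-\varphi_{\bc,\bx^n(t)}$. Let
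$$
\ell_n(t)=X_n+\gamma_n(t-\tau_n),\qquad\gamma_n\to\gamma\ge\sigma_0,\qquad x_m^n(\tau_n)-X_n\to+\infty .
$$
Assume that
\begin{enumerate}
\item[(a)] $|r_n(t,x)|\le\eps/2$ for $t\in[s_n,\tau_n]$ and $x\ge\ell_n(t)$;
\item[(b)] $\|r_n(s_n)\|_{\ell_n(s_n)+R_n}\to0$ whenever $R_n\to+\infty$.
\end{enumerate}
Then a subsequence of $r_n(\tau_n,X_n+\cdot)$ converges in $\|\cdot\|_0$ to the initial datum of a $\gamma$-fast solution.
\end{lemma}
\begin{proof}
Let $a=a_\gamma$, fix $T,R\ge0$, and put $\tau_n'=\tau_n-T$. We first show that
\begin{equation}\label{tail}
\limsup_{n\to\infty}\int\Psi_a(x-\ell_n(\tau_n')-R)\,\rho(r_n(\tau_n'))\,dx\le C_*e^{-aR}.
\end{equation}
Choose $\gamma'\in[\gamma-\eta,\gamma-\eta/2]$, different from $c_m$ if $m\ge1$, and set
$$
z_n(t)=\ell_n(\tau_n')+R+\gamma'(t-\tau_n'),\qquad \mathcal I_n(t)=\int\Psi_a(x-z_n(t))\rho(u_n(t))\,dx .
$$
Take $A_0$ with $\sum_l\varphi_{c_l}(A_0)\le\eps/2$, and fix $A>A_0$. Let $s_n'\in[s_n,\tau_n']$ be the smallest time such that $x_m^n-z_n\ge A$ on $[s_n',\tau_n']$. On this interval, for large $n$:
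\begin{itemize}
\item $|u_n|\le\eps$ for $\ell_n\le x\le x_m^n-A_0$, by (a);
\item $z_n(t)-\ell_n(t)\ge R+\frac\eta3(\tau_n'-t)$;
\item if $m\ge1$, then $|\dot x_m^n-\dot z_n|\ge\frac12|c_m-\gamma'|$.
\end{itemize}
The right-hand side of \eqref{am} is thus at most $Ca(e^{-a(z_n-\ell_n)}+e^{-a(x_m^n-A_0-z_n)})$. Integrating in time, we get
$$
\mathcal I_n(\tau_n')\le\mathcal I_n(s_n')+C_*e^{-aR}+C'e^{-aA},
$$
where $C_*=3C/\eta$ and $C'$ is independent of $A$ and $n$.

Either $s_n'=s_n$ or $z_n(s_n')=x_m^n(s_n')-A$. In both cases $\|r_n(s_n')\|_{z_n(s_n')}\to0$, by (b) or by Lemma \ref{modul}. Hence $\mathcal I_n(s_n')\le\sum_lE(\varphi_{c_l})+o(1)$. At time $\tau_n'$ we have $x_m^n-z_n\to\infty$ and $\|r_n\|_{x_m^n}\to0$. So $\mathcal I_n(\tau_n')$ equals $\sum_lE(\varphi_{c_l})$ plus the integral in \eqref{tail}, up to $o(1)$. Letting $n\to\infty$ and then $A\to\infty$ proves \eqref{tail}.

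By \eqref{flux}, $u_n(\tau_n)-u_n(\tau_n-T)$ is bounded in $H^2$ for fixed $T$. By \eqref{tail}, for fixed $L$ and large $T$,
$$
\limsup_n\|u_n(\tau_n-T)\|^2_{H^1(X_n-L,X_n+L)}\le2C_*e^{-a(\gamma T-L)} .
$$
As $T$ is arbitrary, $u_n(\tau_n,X_n+\cdot)$ is precompact in $H^1(-L,L)$, and so is $r_n(\tau_n,X_n+\cdot)$. Estimate \eqref{tail} with $T=0$ controls the right tail. A subsequence therefore converges in $\|\cdot\|_0$ to some $f\in B_M$.

Let $U$ be the solution with datum $f$. By Lemma \ref{propag}, $r_n(\tau_n-T,X_n+\cdot)\to U(-T)$ in $H^1_{loc}$. We pass to the limit in (a) and in \eqref{tail}. Since $e^{aR}\Psi_a(x-R)$ increases to $e^{ax}$ as $R\to\infty$, the solution $U$ is $\gamma$-fast.
\end{proof}

\subsection{A rigidity alternative}
\begin{proposition}\label{altern}
Let $\Omega\subset B_M$ be closed for $\|\cdot\|_0$ and invariant under translations and under the forward flow. Let $0\ne f\in\Omega$ and $c\ge\sigma_0$ satisfy $N_a(f)<\infty$ for some $a>k_c$, and $Z_c(f)\le0$. Then either $f$ is a translate of $\varphi_c$, or $\varphi_{c^*}\in\Omega$ for some $c^*>c$.
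\end{proposition}
\begin{proof}
We may assume $a<2$. Let $\mathcal G$ be the set of $\gamma\ge\sigma_0$ for which there is a $\gamma$-fast solution $V$ with $V(0)\in\Omega$ and $|V(0,0)|=\eps/2$.

{\it Step 1. If $f$ is not a translate of $\varphi_c$, then $\mathcal G$ contains some $\gamma>c$.}
Let $U$ be the solution with datum $f$. By Theorem \ref{mono}, $Z_c(U(1))<0$. By Lemma \ref{Zcont} we can choose $c<\gamma<c'$ so close to $c$ that $Z_{c'}(U(1))<0$ and $k':=k_{c'}<\min(a,a_\gamma)$. Theorem \ref{mono} and Lemma \ref{Zcont} give $\alpha>0$ such that
\begin{equation}\label{growth}
N_{k'}(U(t))\ge\alpha e^{k'c't},\qquad t\ge1 .
\end{equation}
Suppose that for some $n$ we had $|U(t,x)|\le\eps/2$ for all $t\ge0$ and $x\ge n+\gamma t$. Lemma \ref{almost}(i) with $W=e^{k'x}$ would give $e^{-k'\gamma t}N_{k'}(U(t))=O(t)$, contradicting \eqref{growth}.

For each large $n$ there is thus a first time $\tau_n>0$ at which $|U(\tau_n,X_n)|=\eps/2$ for some $X_n\ge n+\gamma\tau_n$. Since $U\in C(\R;H^1)$, we have $\tau_n\to\infty$. Lemma \ref{compact}, with $m=0$, $u_n=U$, $s_n=0$ and $\gamma_n=\gamma$, shows that $\gamma\in\mathcal G$.

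{\it Step 2. The set $\mathcal G$ is compact.}
For $\gamma\in\mathcal G$ and the corresponding $V$, \eqref{lip} gives
$$
\eps^2/4\le\int_0^\infty\rho(V(0))\le N_{a_\gamma}(V(0))\le e^CN_{a_\gamma}(V(-1))\le e^CC_*e^{-a_\gamma\gamma}.
$$
So $\mathcal G$ is bounded. It is closed by Lemma \ref{compact}, applied to $\gamma_n$-fast solutions on $[-n,0]$ with $m=0$ and $X_n=0$.

{\it Step 3.} Assume that $f$ is not a translate of $\varphi_c$. Let $c^*=\max\mathcal G>c$ and let $V$ be a corresponding solution. By \eqref{Zfast}, the pair $(V(0),c^*)$ satisfies the hypotheses of the proposition. Step 1 and the maximality of $c^*$ force $V(0)$ to be a translate of $\varphi_{c^*}$.
\end{proof}

\section{Resolution into a train of solitary waves}\label{s5}
From now on $u$ is a fixed solution and $M=\|u(0)\|_{H^1}$. Given $\sigma>|\kappa|$, we use Section \ref{s4} with $\sigma_0=(\sigma+|\kappa|)/2$.

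\subsection{Maximal patterns}
\begin{definition}
A \emph{window} is a sequence of intervals $I_n=[t_n,T_n)$ with $T_n\le+\infty$ and $T_n-t_n\to\infty$. A sequence of times $s_l\in I_{n_l}$ is \emph{admissible} if $n_l\to\infty$ and $T_{n_l}-s_l\to\infty$. A finite sequence of speeds $\bc$, possibly empty, is a \emph{pattern} of the window if $d_\bc(u(s_l))\to0$ along some admissible sequence.
\end{definition}
Initial segments of patterns are patterns. By a diagonal argument, a limit of patterns of given length is a pattern. Since $\sum_iE(\varphi_{c_i})\le M^2$, the patterns with all entries $\ge\sigma$ have bounded length and bounded entries. Among them there is therefore a largest one for the lexicographic order, in which a sequence is larger than its proper initial segments. We call it the \emph{$\sigma$-maximal pattern}.

For $\bc$ of length $m$, let $\Omega(\bc)$ be the set of $f\in B_M$ such that
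$$
\|u(s_l)-\varphi_{\bc,\bx^l}-f(\cdot-x_{m+1}^l)\|_{x^l_{m+1}}\to0
$$
along some admissible sequence, for some $x_1^l>\dots>x_{m+1}^l$ whose gaps tend to infinity. This set is translation invariant, and it is closed by a diagonal argument. It is invariant under the forward flow by Lemma \ref{propag}. So Proposition \ref{altern} applies to it. Moreover, $(\bc,c)$ is a pattern if and only if $\varphi_c\in\Omega(\bc)$.

In the next two statements we assume that
\begin{equation}\label{hyp}
\bc=(c_1,\dots,c_m)\text{ is the $\sigma$-maximal pattern of }(I_n),\qquad d_\bc(u(t_n))\to0 .
\end{equation}
The second condition can always be arranged by replacing the window with $[s_l,T_{n_l})$, where $s_l$ is a sequence along which $\bc$ is attained. Put $r(t)=u(t)-\varphi_{\bc,\bx(t)}$, and choose $y_n\in\R$ such that
$$
x_m(t_n)-y_n\to+\infty,\qquad\|r(t_n)\|_{y_n}\to0 .
$$
We first show that nothing catches up with a maximal pattern from behind.

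\begin{lemma}\label{behind}
Assume \eqref{hyp}. There is $\delta_0\in(0,\sigma-\sigma_0)$ such that the following holds for large $n$. If $t_n\le t\le T_n-1/\delta_0$ and $d_\bc(u)\le\delta_0$ on $[t_n,t]$, then
$$
|r(t,x)|<\eps/2\qquad\text{for all } x\ge y_n+(\sigma-\delta_0)(t-t_n).
$$
\end{lemma}
\begin{proof}
Otherwise, along a subsequence, the statement fails with some $\delta_n\to0$ in place of $\delta_0$. Let $\tau_n$ be the first time of failure. Then $|r(\tau_n,X_n)|=\eps/2$ for some $X_n\ge y_n+(\sigma-\delta_n)(\tau_n-t_n)$, and $(\tau_n)$ is admissible.

Since $\|r(\tau_n)\|_{x_m(\tau_n)}\to0$, we have $x_m(\tau_n)-X_n\to\infty$. Lemma \ref{propag}, with a zero profile placed at $y_n$, gives $\|r(t_n+t)\|_{y_n}\to0$ locally uniformly in $t$. Hence $\tau_n-t_n\to\infty$. Lemma \ref{compact} now yields a nonzero $f\in\Omega(\bc)$ which is the datum of a $\sigma$-fast solution. By \eqref{Zfast} and Proposition \ref{altern}, $(\bc,c)$ is a pattern for some $c\ge\sigma$. This contradicts maximality.
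\end{proof}

\subsection{Persistence of the maximal pattern}
The entries of $\bc$ are not known to be ordered or distinct, so the stability theorem of \cite{EM} does not apply. Maximality replaces it.

\begin{proposition}\label{persist}
Under assumption \eqref{hyp}, $d_\bc(u(s_l))\to0$ along every admissible sequence.
\end{proposition}
\begin{proof}
We argue by induction on
$$
\nu(\bc)=\#\{l<m:\ c_l=c_{l+1}\},
$$
for all thresholds $\sigma$ and all windows at once. Assume that the result holds for all smaller values of $\nu$, if any, and fails for $\bc$. Then $m\ge1$. Choose $\theta\in(0,\delta_0/3)$ so small that:
\begin{itemize}
\item $3\theta<|c_l-c_{l+1}|$ whenever $c_l\ne c_{l+1}$;
\item $k_{c'}<a_c<2k_{c'}$ for $c,c'\in[c_l-\theta,c_l]$ and $l\le m$;
\item no pattern $(b_1,\dots,b_{m+1})$ satisfies $\max_{l\le m}|b_l-c_l|\le\theta$ and $b_{m+1}\ge\sigma-\theta$.
\end{itemize}
The last condition can be met by maximality, since limits of patterns are patterns.

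Next take $\delta\le\delta_0$ small enough for Lemma \ref{modul}. After extracting a subsequence, there is an admissible sequence $T_n^*$ such that
\begin{equation}\label{exit}
d_\bc(u)\le\delta\ \text{ on } K_n=[t_n,T_n^*],\qquad d_\bc(u(T_n^*))=\delta .
\end{equation}
We may also assume that on $K_n$ we have $|r|\le\eps/4$ for $x\ge x_m$, and $u(t,x_l(t))\ge\frac12\varphi_{c_l}(0)$ for all $l$. Fix $A_0$ with $\sum_l\varphi_{c_l}(A_0)\le\eps/4$.

We prove successively for $i=1,\dots,m$ that
\begin{equation}\label{claim}
\sup_{t\in K_n}d_{\bc^i}(u(t))\to0 .
\end{equation}
For $i=m$ this contradicts \eqref{exit}. Assume \eqref{claim} for $i-1$; it is trivial for $i-1=0$. By Lemma \ref{modul}(ii), $x_{i-1}-x_i\to\infty$ uniformly on $K_n$. For $t\in K_n$ put
$$
f_n(t)=\Bigl(u(t)-\sum_{l<i}\varphi_{c_l}(\cdot-x_l(t))\Bigr)(x_i(t)+\cdot).
$$
Let $\K\subset\Omega(\bc^{i-1})$ be the set of limit points, for $\|\cdot\|_0$, of the sequences $f_n(s_n)$ with $s_n\in K_n$. It does not contain $0$.

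\medskip
{\it Step 1. Compactness.}
Let $\gamma=c_i-\theta$ and $s_n\in K_n$. If $s_n-t_n$ is bounded, then $f_n(s_n)\to\varphi_{c_i}$ by Lemma \ref{propag}. If $s_n-t_n\to\infty$, we apply Lemma \ref{compact} on $[t_n,s_n]$ to $\bc^{i-1}$, with $X_n=x_i(s_n)+A_0$ and $\gamma_n=\gamma$. Since $\dot x_i\ge\gamma$, we have $\ell_n\ge x_i+A_0$. This gives (a), and also (b) because $d_\bc(u(t_n))\to0$.

So every sequence $f_n(s_n)$ has a convergent subsequence, and $\K$ is compact. By Definition \ref{deffast}, \eqref{Zfast} and \eqref{Zsol},
$$
\sup_{f\in\K}N_{a_\gamma}(f)<\infty,\qquad Z_\gamma\le0\ \text{ on }\K .
$$
In particular, $Z_c(f)$ is continuous on $[\gamma,c_i]\times\K$. By Lemma \ref{propag}, if $U$ is a solution with $U(0)\in\K$, then for each $t\le0$ a translate of $U(t)$ belongs to $\K$.

\medskip
{\it Step 2. Either \eqref{claim} holds, or $\K$ contains a slower solitary wave.}
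The function
$$
\Lambda(f)=\sup\bigl(\{\gamma\}\cup\{c\in[\gamma,c_i]:Z_c(f)<0\}\bigr)
$$
is translation invariant and lower semicontinuous on $\K$. We have $Z_{\Lambda(f)}(f)\le0$, with equality if $\Lambda(f)<c_i$. Let $c^-$ be the minimum of $\Lambda$ on $\K$, attained at $f^-$.

If $c^-=c_i$, then $Z_{c_i}\le0$ on $\K$. By Proposition \ref{altern} and maximality, every element of $\K$ is a translate of $\varphi_{c_i}$. This proves \eqref{claim}.

Assume from now on that $c^-<c_i$, and let $U$ be the solution with datum $f^-$. For $t\le0$, Theorem \ref{mono} gives $\Lambda(U(t))\le\Lambda(f^-)$. Equality holds by minimality. Hence $Z_{c^-}(U(t))=0$ for all $t\le0$, and Theorem \ref{mono} shows that $f^-$ is a translate of $\varphi_{c^-}$. It remains to exclude this slowing down.

\medskip
{\it Step 3. A window that avoids $\bc^i$.}
Along a subsequence, $f_n(T_n')\to f^-$ for some $T_n'\in K_n$. Let $c'=(c^-+c_i)/2$, so that $Z_{c'}(f^-)\ge0$. By \eqref{Zsol} there is $\alpha>0$ such that $Z_{c'}(g)<0$ for all $g\in\K$ with $\|g-\varphi_{c_i}\|_0\le\alpha$. Let $t_n'$ be the last time in $[t_n,T_n']$ at which $\|f_n-\varphi_{c_i}\|_0\le\alpha$. For large $n$ we have $t_n'<T_n'$ and
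\begin{equation}\label{avoid}
\|f_n(t)-\varphi_{c_i}\|_0\ge\alpha\qquad\text{on } I_n'=[t_n',T_n').
\end{equation}
Along a subsequence, $f_n(t_n')\to g$ with $Z_{c'}(g)<0$. So $g$ is not a translate of $f^-$, and Lemma \ref{propag} implies $T_n'-t_n'\to\infty$. Thus $(I_n')$ is a window, and its patterns are patterns of $(I_n)$.

By Proposition \ref{altern} applied to $g$, the window $(I_n')$ has a pattern $(\bc^{i-1},c)$ with $c\ge c'$. Let $\bb$ be its $(\sigma-\theta)$-maximal pattern. After extraction, $\bb$ is attained along admissible times $s_n\in I_n'$. By \eqref{claim} for $i-1$ and Lemma \ref{modul}(ii), $\bb$ agrees with $\bc$ at indices smaller than $i$. Therefore $\bb$ has length at least $i$, and
\begin{equation}\label{bi}
\bb^{i-1}=\bc^{i-1},\qquad b_i\ge c'>c^-,\qquad b_i\ne c_i,
\end{equation}
the last point by \eqref{avoid}.

By Lemma \ref{modul}(ii) and the choice of $\theta$, the length of $\bb$ is at most $m$ and $|b_l-c_l|\le\theta$. In particular $b_l=b_{l+1}$ implies $c_l=c_{l+1}$, so $\nu(\bb)\le\nu(\bc)$.

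Suppose that $\nu(\bb)<\nu(\bc)$. By the induction hypothesis, $\bb$ is attained along every admissible sequence of the window $[s_n,T_n')$. By Lemma \ref{propag}, $(\bc^{i-1},c^-)$ is attained along $T_n'-L_n$ if $L_n\to\infty$ slowly enough. Hence $b_i=c^-$, contrary to \eqref{bi}.

Therefore $\nu(\bb)=\nu(\bc)$, and every equality $c_l=c_{l+1}$ also holds for $\bb$. Let $q\ge i$ be the largest index with $c_i=\dots=c_q$. Then $\bb$ has length at least $q$, and
\begin{equation}\label{group}
b_i=\dots=b_q=:b\ne c_i .
\end{equation}

\medskip
{\it Step 4. A group of waves cannot change its common speed.}
If $q=m$, define $x_{m+1}(t)=y_n+(\sigma-\delta_0)(t-t_n)$. In all cases set, on $[t_n,s_n]$,
$$
\Delta=x_q-x_{q+1},\quad z=\frac{x_q+x_{q+1}}2,\quad \mathcal S_n(t)=\int\Psi_{a_0}(x-z(t))\Bigl(\rho-\frac hb\Bigr)(u(t))\,dx .
$$
We have $|u|\le\eps$ on $[x_{q+1}+A_0,x_q-A_0]$; for $q=m$ this uses Lemma \ref{behind}. The speed $\dot z$ is bounded and at least $\sigma_0$. Moreover $|\dot\Delta|\ge\theta$, so $\Delta$ is monotone. It tends to infinity at both endpoints: this follows from Lemma \ref{modul} if $q<m$, and from $\dot\Delta>0$ and the choice of $y_n$ if $q=m$. Lemma \ref{almost}(ii) then gives
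$$
\mathcal S_n(s_n)-\mathcal S_n(t_n)\le C\int_{t_n}^{s_n}e^{-a_0\Delta(t)/2}\,dt\longrightarrow0 .
$$

By \eqref{hyp} and the choice of $y_n$, $\mathcal S_n(t_n)\to\sum_{l\le q}S_b(\varphi_{c_l})$. To estimate $\mathcal S_n(s_n)$, split the line at $x_{q+1}+A_0$ and at $x_q-A$, where $A>A_0$. On the left part the weight tends to zero. On the middle part the integrand is nonnegative, because $|u|\le\eps$. The right part converges to $\sum_{l\le q}S_b(\varphi_{b_l})$ as $n\to\infty$ and then $A\to\infty$. Hence
$$
\sum_{l\le q}S_b(\varphi_{b_l})\le\sum_{l\le q}S_b(\varphi_{c_l}).
$$
By \eqref{bi} and \eqref{group}, this means $S_b(\varphi_b)\le S_b(\varphi_{c_i})$, which contradicts \eqref{action}. The case $c^-<c_i$ is thus impossible, and \eqref{claim} is proved.
\end{proof}

\subsection{End of the proof of Theorem \ref{resolution}}
Fix $\sigma>|\kappa|$ and let $\bc=(c_1,\dots,c_m)$ be the $\sigma$-maximal pattern of the window $[n,+\infty)$. It is attained along some $t_n\to\infty$. Proposition \ref{persist}, applied to $[t_n,+\infty)$, gives $d_\bc(u(t))\to0$ as $t\to+\infty$. By Lemma \ref{modul}, $\dot x_i\to c_i$ and $x_i-x_{i+1}\to+\infty$. In particular, $c_1\ge\dots\ge c_m\ge\sigma$.

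By Lemma \ref{behind} with one fixed large $n$, there is $y\in\R$ such that $|r(t,x)|<\eps/2$ for all large $t$ and $x\ge y+(\sigma-\delta_0)t$. Let $\tau_n\to\infty$ be arbitrary, and put
$$
X_n=(\sigma-\delta_0/2)\tau_n,\qquad\ell_n(t)=\delta_0\tau_n/2+(\sigma-\delta_0)t .
$$
Choose $s_n\to\infty$ so slowly that $s_n\le\tau_n/2$ and $\|r(s_n)\|_{\delta_0\tau_n/2}\to0$. Then Lemma \ref{compact} applies, and a subsequence of $r(\tau_n,X_n+\cdot)$ converges in $\|\cdot\|_0$. Since $\sigma\tau_n-X_n\to+\infty$ and $(\tau_n)$ was arbitrary, we obtain
$$
\lim_{t\to+\infty}\|u(t)-\varphi_{\bc,\bx(t)}\|_{H^1(x>\sigma t)}=0 .
$$

Let $|\kappa|<\sigma'<\sigma$ and let $\bc'$ be the $\sigma'$-maximal pattern. Both $d_\bc(u(t))$ and $d_{\bc'}(u(t))$ tend to zero. By Lemma \ref{modul} and maximality, $\bc$ is the initial segment of $\bc'$ formed by its entries $\ge\sigma$, with the same centers for large $t$. Letting $\sigma\searrow|\kappa|$ defines the $c_i^+$ and the $x_i^+$, and proves \eqref{cv} in the region $x>\sigma t$. The region $x<-\sigma t$ is treated by applying this result to $-u(t,-x)$, which solves \eqref{eq} with $-\kappa$. \hfill$\square$

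\subsection{Proof of Theorem \ref{rigidity}}
Apply Theorem \ref{resolution} to $u$ and to $u(-t,-x)$, with $\sigma$ smaller than $\liminf x(t)/t$ and different from the moduli of all the limit speeds. By localization, the energy in $|x|\le\sigma|t|$ tends to zero, and each decomposition contains exactly one wave. The two waves have the same energy, hence the same speed $c>|\kappa|$. Thus $u(t)-\varphi_c(\cdot-y(t))\to0$ in $H^1(\R)$ as $|t|\to\infty$, for some $y(t)=ct+o(t)$.

Take $\sigma_0<\gamma<c$. For $X$ large, Lemma \ref{compact} applies to $u$ on $[-n,0]$, with $m=0$ and $\ell_n(t)=X+\gamma t$. So $u(\cdot,X+\cdot)$ is $\gamma$-fast, which gives $N_{a_\gamma}(u(0))<\infty$ and $Z_\gamma(u(0))\le0$. Letting $\gamma\nearrow c$, we get $Z_c(u(0))\le0$.

Let $\Omega$ be the closure for $\|\cdot\|_0$ of the set of translates of $u(t)$, $t\ge0$. Its elements have energy at most $E(u)=E(\varphi_c)$, so it contains no $\varphi_{c^*}$ with $c^*>c$. By Proposition \ref{altern}, $u(0)$ is a translate of $\varphi_c$. \hfill$\square$

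\section{Appendix}
\subsection{Proof of Lemma \ref{almost}}
From $u_t=-j_x$ and $j-j_{xx}=\kappa u+u^2$ we obtain the local conservation laws
$$
\partial_t\rho+\partial_x(2uj-h)=0,\qquad\partial_th+\partial_x(j^2-j_x^2)=0 .
$$
Let $\omega=W'(\cdot-z)$, so that $|\omega'|\le a\omega$ (with $a=a_0$ in case (ii)). Let $\Sigma$ be the supremum in \eqref{am}. The left-hand side of \eqref{am} equals $\Phi(\dot z)$, where
$$
\Phi(\gamma)=\int\omega\bigl[2uj-h-\lambda(j^2-j_x^2)-\gamma(\rho-\lambda h)\bigr].
$$
Since $\lambda|\kappa|\le|\kappa|/\sigma_0<1$, for small $\eps$ we have $\rho-\lambda h\ge0$ wherever $|u|\le\eps$. Hence $\int\omega(\rho-\lambda h)\ge-C\lambda\Sigma$. It therefore suffices to prove $\Phi(\gamma)\le C\Sigma$ for $\gamma=c-\eta$ in case (i), and for $\gamma=\sigma_0$ in case (ii).

Put $g=p*u$, so that $j=\kappa g+p*u^2$. The part of $\Phi(\gamma)$ that is quadratic in $u$ is
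\begin{multline*}
\Phi_2=\int\omega\bigl[-(1-\lambda\kappa)(\gamma-\kappa)u^2+2\kappa(1-\lambda\kappa)u(g-u)\\
-\lambda\kappa^2(g-u)^2+\lambda\kappa^2g_x^2-\gamma u_x^2\bigr].
\end{multline*}
By \eqref{weight}, $0\le\int\omega ug\le\mu_a|u|_\omega^2$ and $|g_x|_\omega\le\mu_a|u_x|_\omega$. With $\vartheta=\max((2\mu_a-1)\kappa,-\kappa)\ge0$, this gives
$$
\Phi_2\le-(1-\lambda\kappa)(\gamma-\vartheta)|u|_\omega^2-(\gamma-\lambda\kappa^2\mu_a^2)|u_x|_\omega^2 .
$$

In case (i), $a\le a_c$ implies $\mu_a\le2c/(c+\kappa)$. For either sign of $\kappa$ it follows that
$$
c-\vartheta\ge\frac{(c-|\kappa|)^2}{c+|\kappa|}\ge\frac{(\sigma_0-|\kappa|)^2}{\sigma_0+|\kappa|}=:2\eta ,
$$
and so $\Phi_2\le-\eta|u|_\omega^2$. In case (ii), we choose $a_0$ so small that $\vartheta<\sigma_0$ and $\mu_{a_0}|\kappa|<\sigma_0$. In both cases $\Phi_2\le-\eta'|u|^2_\omega$, with $\eta'>0$ depending only on $\sigma_0$ and $\kappa$.

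By \eqref{weight} and $\|u\|_{L^\infty}\le M$, the cubic and quartic terms of $\Phi(\gamma)$ are bounded by $C|u|_\omega|u^2|_\omega$. The constant is uniform, because $a$ stays away from $2$ and $\lambda\gamma\le1$. Finally, $|u^2|_\omega^2\le\eps^2|u|_\omega^2+M^4\Sigma$. Therefore
$$
\Phi(\gamma)\le-\tfrac{\eta'}2|u|_\omega^2+C|u^2|_\omega^2\le C\Sigma
$$
for $\eps$ small enough. \hfill$\square$

\end{document}
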